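\documentclass[pra,aps]{revtex4}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand\beq{\begin{equation}}
\newcommand\eeq{\end{equation}}
\renewcommand\rho\varrho
\newcommand\kf{k_{\rm F}}
\newcommand\gL{\gamma_\Lambda}
\newcommand\Pin{\Pi_{\rm in}}
\newcommand\Pout{\Pi_{\rm out}}
\newcommand\UV{{\rm UV}}
\newcommand\IR{{\rm IR}}
\newcommand\dG{d\Gamma}
\newcommand\cE{{\mathcal E}}
\newcommand\cS{{\mathcal S}}
\newcommand\cG{{\mathcal G}}
\newcommand\cP{{\mathcal P}}
\newcommand\cT{{\mathcal T}}
\newcommand\cY{{\mathcal Y}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}

\title{Ground State Energy of the Low Density Fermi Gas to Third Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the low density expansion of the ground state energy of a Fermi gas
through third order in the coupling, in the thermodynamic limit. The pair
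potential is positive, radial and of finite range, and it may have a hard core.
The number of spin states and their densities are arbitrary. In 3D this
establishes the Huang--Yang formula for hard spheres, with a remainder of the
optimal order $a^3\rho^{8/3}$. It also identifies the term of that order, in
which the effective range and the $p$-wave scattering length first appear. In 2D
we obtain the terms of order $\rho^2|\ln(\rho a^2)|^{-2}$ and
$\rho^2|\ln(\rho a^2)|^{-3}$.
\end{abstract}

\maketitle

\section{Introduction}

Consider fermions with $q$ spin states, of densities $\rho_\sigma$ and total
density $\rho$, that repel each other through a potential $v$ of scattering
length $a$. Perturbation theory predicts that, in 3D and with $\hbar^2/2m=1$, the
ground state energy per unit volume is
\beq\label{formula}
e=\frac35(6\pi^2)^{2/3}\sum_\sigma\rho_\sigma^{5/3}
+\gamma\sum_{\sigma<\tau}\rho_\sigma\rho_\tau+\gamma^2E_2+\gamma^3E_3+E_{\rm sr}
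+\dots,\qquad \gamma=8\pi a .
\eeq
The functions $E_2\sim\rho^{7/3}$ and $E_3\sim\rho^{8/3}$ do not depend on $v$.
The term $E_{\rm sr}\sim a^3\rho^{8/3}$ contains two further scattering
parameters. The second order term is due to Huang, Lee and Yang \cite{HY,LeeY}.
The third order goes back to De Dominicis and Martin \cite{DM}; see also
\cite{AE,HF}, and \cite{Ch} for unequal densities. In 2D there is a similar
expansion with $\gamma\approx8\pi/|\ln(\rho a^2)|$; see \cite{Ka,Be}.

Lieb, Seiringer and Solovej \cite{LSS} proved the first order in both dimensions,
hard cores included. Their 3D error bounds were improved in \cite{FGHP,Gi} for
regular potentials. Giacomelli, Hainzl, Nam and Seiringer \cite{GHNS1,GHNS2} then
proved the Huang--Yang term for $v\in L^2$ and two comparable densities, with an
error $O(\rho^{7/3+1/120})$. For hard spheres, Lauritsen's upper bound \cite{La}
stops just short of this order. In 2D, Hainzl, Saxler and Seiringer \cite{HSS}
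proved the second order as an upper bound and conjectured the lower bound. For
$q=1$ the only interaction term in (\ref{formula}) is the $p$-wave part of
$E_{\rm sr}$, and this case was settled by Lauritsen and Seiringer
\cite{LS1,LS2}.

We shall prove all of (\ref{formula}), and its 2D analogue, under the hypotheses
of \cite{LSS}. There are three obstacles.

\begin{itemize}
\item The Fermi sea has no gap. An excess energy density $\zeta^2$ allows a
density of excitations of order $\zeta$, so that estimates by the number of
excitations alone cannot reach the third order.

\item The integral of $v$ may be infinite. In the lower bound, $v$ may therefore
enter the error terms only when multiplied by a scattering solution.

\item A trial function has to vanish on the hard cores, and it also has to carry
the correlations at the Fermi wavelength. A Jastrow factor does the first, but it
changes the norm by a factor exponential in the volume.
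\end{itemize}

The proof is written for 3D. Its many-body part does not depend on the dimension,
and Section~\ref{2dsect} supplies the two-body input for 2D.

\section{Model and Main Results}

The Hamiltonian is
\beq
H=\sum_{i=1}^N-\Delta_i+\sum_{i<j}v(x_i-x_j)
\eeq
in a cube of side $L$ in ${\mathbb R}^d$, with Dirichlet boundary conditions.
There are $N_\sigma$ particles of species $\sigma=1,\dots,q$, and the wave
function is antisymmetric within each species. The potential
$v:{\mathbb R}^d\to[0,\infty]$ is measurable and radial, vanishes for $|x|>R_0$,
and has scattering length $a>0$. Let $E_0(\{N_\sigma\},L)$ be the ground state
energy. We use the standard facts \cite{Ru,Ro} that, below close packing,
$L^{-d}E_0$ has a limit $e(\{\rho_\sigma\})$ as $L\to\infty$ with
$N_\sigma/L^d\to\rho_\sigma$, that $e$ is convex, and that
\beq\label{sub}
e\big(\{N_\sigma/(L+R_0)^d\}\big)\leq(L+R_0)^{-d}E_0(\{N_\sigma\},L).
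\eeq

In 3D the $s$- and $p$-wave scattering lengths are given by
\beq\label{scat}
4\pi a=\min\int\big(|\nabla\varphi|^2+\tfrac12v\varphi^2\big)dx,\qquad
12\pi a_p^3=\min\int\big(|\nabla\varphi|^2+\tfrac12v\varphi^2\big)|x|^2dx,
\eeq
over radial $\varphi$ tending to $1$ at infinity. Call the minimizers $\varphi_0$
and $\varphi_1$. The effective range $r_e$ is defined by
\beq\label{re}
2\pi a^2r_e=\int\big[(1-a/|x|)^2-\varphi_0(x)^2\big]dx .
\eeq
For hard spheres $a_p=a$ and $r_e=2a/3$.

Let $k_\sigma=(6\pi^2\rho_\sigma)^{1/3}$ and $\kf=\max_\sigma k_\sigma$, and
write $\int_p=(2\pi)^{-d}\int dp$. We describe a collision of species
$\sigma,\tau$ by incoming momenta $h,h'$ and outgoing momenta $p,p'$, with
\[
p+p'=h+h',\qquad k=\tfrac12(p-p'),\qquad l=\tfrac12(h-h').
\]
Let $P$ be the characteristic function of $\{|h|\leq k_\sigma,|h'|\leq k_\tau\}$
and $Q$ that of $\{|p|>k_\sigma,|p'|>k_\tau\}$. Put
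$t_{\sigma\tau}=QP/(2k^2-2l^2)$. If two of the four momenta are fixed, one
remains free, and we define
\begin{align}
I_{\sigma\tau}(h,h')&=\int_k\Big(t_{\sigma\tau}-\frac P{2k^2}\Big),&
J_{\sigma\tau}(p,p')&=\int_ht_{\sigma\tau},\label{defI}\\
X_{\sigma\tau}(p,h')&=\int_ht_{\sigma\tau},&
Y_{\sigma\tau}(p,h)&=\int_{h'}t_{\sigma\tau}.\nonumber
\end{align}
These functions are square integrable (see the appendix). The coefficients in
(\ref{formula}) are
\begin{align}
E_2&=-\sum_{\sigma<\tau}\int_{h,h'}I_{\sigma\tau},\label{E2}\\
E_3&=\sum_{\sigma<\tau}\Big(\int_{h,h'}I_{\sigma\tau}^2+\int_{p,p'}J_{\sigma\tau}^2\Big)
-\sum_{\sigma\neq\tau}\int_{p,h'}X_{\sigma\tau}^2
+\sum_{\sigma,\tau,\tau'\ {\rm distinct}}\int_{p,h}Y_{\sigma\tau}Y_{\sigma\tau'},\label{E3}\\
E_{\rm sr}&=\frac{3\pi}5\big(a^2r_e+2a_p^3\big)\sum_{\sigma<\tau}\rho_\sigma\rho_\tau(k_\sigma^2+k_\tau^2)
+\frac{12\pi}5a_p^3\sum_\sigma\rho_\sigma^2k_\sigma^2 .\label{Esr}
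\end{align}
The last two sums in (\ref{E3}) run over ordered pairs and triples.

\begin{thm}\label{T1}
Let $d=3$ and $\gamma=8\pi a$. There is an absolute constant $\kappa>0$ such
that, for small $\kf a$,
\[
e=\frac35\sum_\sigma\rho_\sigma k_\sigma^2+\gamma\sum_{\sigma<\tau}\rho_\sigma\rho_\tau
+\gamma^2E_2+\gamma^3E_3+E_{\rm sr}+a^3\kf^8\,\varepsilon,
\qquad|\varepsilon|\leq C(\kf a)^\kappa .
\]
The constant $C$ and the required smallness depend only on $q$ and $R_0/a$.
\end{thm}

For $q=2$ the integral $E_2$ is evaluated in \cite{GHNS1}. With
$\rho_1=\rho_2=\rho/2$ we obtain in particular
\[
e=\tfrac35(3\pi^2)^{2/3}\rho^{5/3}+2\pi a\rho^2
+\tfrac4{35}(11-2\ln2)(9\pi)^{2/3}a^2\rho^{7/3}+O(a^3\rho^{8/3}).
\]
This is the Huang--Yang formula, now including the hard spheres for which it was
first stated.

In 2D, $a$ is defined by the fact that the radial zero-energy solution is a
multiple of $\ln(|x|/a)$ for $|x|\geq R_0$ \cite{LY}, and
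$k_\sigma=(4\pi\rho_\sigma)^{1/2}$. We define $E_2$ and $E_3$ as above, except
that $P/(2k^2)$ is subtracted in (\ref{defI}) only for $|k|>\kf$.

\begin{thm}\label{T2}
Let $d=2$ and $\gamma=4\pi/\ln\big(2e^{-C_{\rm E}}/(\kf a)\big)$, where
$C_{\rm E}$ is Euler's constant. For small $\kf a$, with constants as in
Theorem~\ref{T1},
\[
e=2\pi\sum_\sigma\rho_\sigma^2+\gamma\sum_{\sigma<\tau}\rho_\sigma\rho_\tau
+\gamma^2E_2+\gamma^3E_3+\gamma^3\kf^4\,\varepsilon,\qquad|\varepsilon|\leq C\gamma^\kappa .
\]
\end{thm}

For potentials of finite range this contains the lower bound conjectured in
\cite{HSS}. Both theorems are uniform in the ratios of the densities. Our
$\kappa$ is small and we do not claim that it is optimal. In 3D one expects
$\varepsilon$ to be of order $\kf a$, with an extra logarithm if $q\geq3$
\cite{AE,HF}.

\section{Outline of Proof}

Let $c_p$ annihilate an excitation of the Fermi sea $\Omega$. We construct a
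two-body operator $A$ such that $c_p+[c_p,A]$ nearly annihilates the ground
state. Proposition~\ref{main} says that the energy of any state equals the
claimed expansion plus two squares, up to small errors. One square is built from
$c_p+[c_p,A]$. The other measures how far a close pair is from the scattering
solution. The lower bound follows by dropping both.

Completing squares with cubic corrections to $c_p$ is the method of
\cite{CHN,GHNS2}. The square that removes the bare potential follows Fournais and
Solovej \cite{FS}, and the Laplace representation of energy denominators is taken
from \cite{GHNS1}. To reach the third order we evaluate the quartic terms that
remain. This rests on Lemma~\ref{apriori}: a product of two annihilation
operators is controlled by the square root of the excess energy, although a
single one is controlled only by its fourth root.

For the upper bound we need a state in which both squares are small. We use a
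non-unitary exponential, as in coupled cluster theory \cite{CK}. It satisfies
exact annihilation identities from which all estimates follow, and its norm is
never needed. A Jastrow factor then trades $v$ for a finite measure with the same
scattering length, as in \cite{FGJMO,HSS}. We interpret the square of this factor
as a survival probability and delete the particles that do not survive, much as
in Mat\'ern's thinning of point processes \cite{Ma}. This preserves the
normalization exactly.

\section{Completing the Squares}\label{sqsect}

We choose units with $\kf=1$ and discard species of zero density. Thus $\gamma$
is small. In this section $v$ is {\it regular}, meaning that it is a positive
radial measure consisting of an integrable function and a multiple of the surface
measure of a sphere. It is supported in $|x|\leq R$, with $R\leq C\gamma$. No
constant will depend on $\int v$. We write $e_*(v)$ for the expansion in
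Theorem~\ref{T1} without its error term.

Put
\[
\Lambda=\gamma^{-2\kappa},\qquad\delta=\gamma^4 .
\]
The letter $C$ denotes constants that depend only on $q$ and $R/a$. From now on
$\alpha\lesssim\beta$ and $\alpha=O(\beta)$ mean $|\alpha|\leq C\Lambda^j\beta$,
with an absolute $j\geq1$. In particular $\ln(1/\delta)\lesssim1$. Finitely many
$j$ occur, and we take $\kappa$ so small that $\Lambda^j\leq\gamma^{-1/10}$ for
all of them.

\subsection{The two-body problem}

The functions $\varphi_0,\varphi_1$ increase with $|x|$ and take values in
$[0,1]$. They solve $2\Delta\varphi_0=v\varphi_0$ and
$2\Delta(\varphi_1x)=v\varphi_1x$, and for $|x|\geq R$ they equal $1-a/|x|$ and
$1-a_p^3/|x|^3$ \cite{LY,LS1}. Hence $\int v\varphi_0=\gamma$ and
$\int v\varphi_1|x|^2=24\pi a_p^3$.

Let $0\leq\xi(p)\leq1$ be a fixed smooth radial function of $p/\Lambda$, equal to
$1$ for $|p|\leq\Lambda/2$ and to $0$ for $|p|\geq\Lambda$. Define
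\beq\label{run}
\cG(k)=\frac{1-\xi(k)^2}{2k^2},\qquad
\frac1{\gL}=\frac1\gamma-\int_k\frac{\xi(k)^2}{2k^2},
\eeq
so that $\gL=\gamma+O(\gamma^2)$. Further, let
\[
b_l(x)=\frac{\gL}\gamma\varphi_0(x)+i\varphi_1(x)\,l\cdot x,\qquad
G(k,l)=\int v\,b_l\,e^{-ik\cdot x}dx=\widehat g(k)+G_1(k,l).
\]
Here $g=(\gL/\gamma)v\varphi_0$ has mass $\widehat g(0)=\gL$, and $G_1$ is real,
odd in $k$ and linear in $l$.

\begin{lem}\label{two}
We have $|x|\varphi_1\leq4R\varphi_0$ for $|x|\leq R$, and hence
\beq\label{Gb}
|\widehat g(k)-\gL|\leq C\gamma\min\{1,R^2k^2\},\qquad
|G_1(k,l)|\leq C\gamma R|l|\min\{1,R|k|\}.
\eeq
For $|l|\lesssim1$ the function $\Phi_l(x)=\int_k\cG(k)G(k,l)e^{ik\cdot x}$ is
continuous, rapidly decaying and $O(1)$, and
\beq\label{Phi}
\Phi_l(x)=1+il\cdot x-b_l(x)+O(\gamma R^2)\qquad\mbox{for }|x|\leq R.
\eeq
\end{lem}

\begin{proof}
With $r=|x|$, the functions $u_0=r\varphi_0$ and $u_1=r^2\varphi_1$ satisfy
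$(u_1'u_0-u_1u_0')'=2r^{-2}u_0u_1\geq0$, and this Wronskian vanishes at $0$. So
$r\varphi_1/\varphi_0$ increases, and at $r=2R$ it is at most $4R$. This gives
(\ref{Gb}). By the scattering equations,
\[
\Phi_l(x)=\frac{\gL}\gamma+il\cdot x-b_l(x)-\int_k\frac{\xi^2}{2k^2}Ge^{ik\cdot x}.
\]
The integral is $O(\gamma)$. For $|x|\leq R$ it equals
$\gL/\gamma-1+O(\gamma R^2)$, by (\ref{run}), (\ref{Gb}) and parity. The decay
holds because $\cG$ is a smooth symbol and $v$ has compact support.
\end{proof}

\subsection{The two squares}

We work on the torus of side $L$, with fields
$\psi_\sigma(x)=L^{-d/2}\sum_pe^{ip\cdot x}a_{p\sigma}$. Let $\Omega$ be the state
with all modes $|p|\leq k_\sigma$ filled. Put $c_{p\sigma}=a_{p\sigma}$ for
$|p|>k_\sigma$ and $c_{p\sigma}=a^*_{-p\sigma}$ otherwise, so that
$c_{p\sigma}\Omega=0$. Let $\epsilon_\sigma(p)=|p^2-k_\sigma^2|+\delta$. Spin
labels will often be suppressed. For a kernel $W$ that is symmetric under
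exchange of the two particles we write
\[
\dG(W)=\frac1{2L^d}\sum_{\sigma,\tau}\ \sum_{p+p'=h+h'}
W_{\sigma\tau}(p,p';h,h')\,a^*_{p\sigma}a^*_{p'\tau}a_{h'\tau}a_{h\sigma}.
\]
The side $L$ is taken large after all other parameters have been fixed, and we
replace momentum sums in kernels by integrals. These sums are convergent Riemann
sums, apart from those involving $\cG G$, which converge by Poisson summation and
Lemma~\ref{two}.

Introduce the cutoffs $\Pin=\xi(h)\xi(h')$, $\Pout=\xi(p)\xi(p')$,
$\theta=\xi(k/8)$ and $\chi=1-\theta$, and the denominator
\[
D=\epsilon_\sigma(p)+\epsilon_\tau(p')+1_{|h|\leq k_\sigma}\epsilon_\sigma(h)
+1_{|h'|\leq k_\tau}\epsilon_\tau(h').
\]
We define
\beq
\omega_\UV=\chi\Pin\frac GD,\qquad\omega_\IR=\theta QP\frac GD,\qquad
\omega=\omega_\UV+\omega_\IR .
\eeq
Let $A_\UV$, $A_\IR$, $A$ and $A_0$ be $\dG$ of $\omega_\UV$, $\omega_\IR$,
$\omega$ and $\omega P=QPG/(2k^2-2l^2+4\delta)$, respectively. The operator
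$A_\UV$ takes two momenta below $\Lambda$ to two momenta above $3\Lambda$. All
momenta in $A_\IR$ are below $9\Lambda$.

Call $\Psi$ {\it admissible} if it is normalized, has finite energy and the same
particle numbers as $\Omega$, and is an eigenvector of the total momentum.
Expectations in such a state are translation invariant, and
\beq\label{cc}
\langle\Psi|c_{p\sigma}c_{p'\tau}|\Psi\rangle=0,
\eeq
since no such product conserves both the particle numbers and the momentum. For a
function $\phi(h,h')$ let $\cP[\phi]=L^{-d}\sum\phi\,a_{h'\tau}a_{h\sigma}$. Thus
$\cP[e^{il\cdot x}]=\psi_\tau(-x/2)\psi_\sigma(x/2)$. With $T_p=[c_p,A]$, the two
squares are
\beq
\cE=L^{-d}\sum_{p}\epsilon(p)\|(c_p+T_p)\Psi\|^2,\qquad
\cS=\frac12\sum_{\sigma,\tau}\int v(x)\big\|\cP[e^{il\cdot x}-\Pin b_l(x)]\Psi\big\|^2dx .
\eeq
We also put $\nu=L^{-d}\sum_p\|c_p\Psi\|^2$ and $\zeta=(\cE+\gamma^4)^{1/2}$.

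\begin{prop}\label{main}
Every admissible $\Psi$ satisfies
\beq\label{nub}
\nu\lesssim\zeta,\qquad
\|(1-\xi)\psi(x)\Psi\|^2\leq C\gamma^2/\Lambda+O(\zeta^2),
\eeq
where $1-\xi$ acts on $\psi$ as a Fourier multiplier, and
\beq\label{key}
\big|L^{-d}\langle\Psi|H|\Psi\rangle-e_*(v)-\cE-\cS\big|\leq\tfrac12\cE+C\gamma^3/\Lambda .
\eeq
\end{prop}

The proof is given in Section~\ref{lowsect}. We first set up estimates needed for
both bounds.

\subsection{Vertices}

We say that a function of several momenta has {\it size} at most $\beta$ if it is
a superposition of products of functions of one momentum, each bounded by $1$,
with coefficients of total modulus at most $\beta$. Suppose that the momenta
range over balls of radius at most $C\Lambda$, and that the function extends to
the doubled balls with its derivatives, up to a fixed order, bounded by $\beta$.
Expanding in a Fourier series shows that its size is $\lesssim\beta$, and at most
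$C\beta$ for unit balls. Characteristic functions of Fermi balls can be absorbed
into the factors. So smoothness is needed only after one has fixed which momenta
lie in their Fermi balls.

\begin{lem}\label{short}
As a function of $(h,h')$, $\int_k\omega_\UV e^{ik\cdot x}$ has size $\lesssim1$,
uniformly in $x$. For $|x|\leq R$ the function
\[
\phi_x=\Pin\big(e^{il\cdot x}-b_l(x)\big)-\int_k(1-\Pout)\,\omega\,e^{ik\cdot x}
\]
has size $\lesssim\gamma$, and $P\phi_x$ has size at most $C\gamma/\Lambda$.
\end{lem}

\begin{proof}
On the supports of $\Pin$ and $P$, respectively,
\beq\label{den}
|\chi/D-\cG|\lesssim(1+|k|)^{-4},\qquad
|(1-\Pout)Q/D-\cG|\leq C|k|^{-4}1_{|k|\geq\Lambda/4},
\eeq
and the same holds for the extensions and their derivatives in $(h,h')$. For the
second bound, note that $\Pout$ is even in $h+h'$ at fixed $k$. It therefore
differs from $\xi(k)^2$ by at most $C\Lambda^{-2}$, and only where
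$|k|\sim\Lambda$. Now use Lemma~\ref{two}, whose error terms are affine in $l$,
and $e^{il\cdot x}=1+il\cdot x+O(\gamma^2)$.
\end{proof}

An {\it annihilating leg} is a field
$F(x)=L^{-d/2}\sum_pm(p)e^{ip\cdot x}c_{p\sigma}$ with $|m|\leq1$. Its adjoint is
a {\it creating leg}. The operator norm is $\|F\|=\|m\|_2$, where norms of
multipliers refer to $L^{-d}\sum_p$. A leg is {\it low} if $m$ is supported in
$|p|\leq20\Lambda$; then $\|m\|_1\lesssim\|m\|_2\lesssim1$. Uniformly in
$k_\sigma\leq1$ we have, for all $s>0$,
\beq\label{shell}
L^{-d}\,\#\{p:\ |p|\leq20\Lambda,\ \epsilon(p)\leq s\}\lesssim s .
\eeq

Each of the operators $A$, $A_0$, $A_\UV$, $A_\IR$ is a superposition
$\int d\mu\int F_1F_2F_3F_4(x)\,dx$ of {\it vertices}. The four legs of a vertex
anticommute. Two are outgoing, and these are creating. Two are incoming, and each
of these creates a hole or annihilates a particle. There are two kinds of
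vertices.

\begin{itemize}
\item In $A_\IR$ write $1/D=\int_0^\infty e^{-sD}ds$. Every leg acquires a factor
$e^{-s\epsilon}$. By (\ref{shell}) its norm is $\lesssim\lambda$, where
$\lambda^2=e^{-\delta s}/(1+s)$.

\item In $A_\UV$ expand in a Fourier series in $(h,h')$ at fixed $p$. One
outgoing leg then has a multiplier $w$ with
$|w(p)|\leq p^{-2}1_{|p|\geq2\Lambda}$. The other may be given the multiplier
$1-\xi(p'/2)$, whose convolution kernel is a measure of mass at most $C$. We call
this leg {\it exceptional}; it is the only one whose norm is not $\lesssim1$. By
symmetry we can choose which outgoing leg is exceptional. The incoming legs are
supported in $|h|<\Lambda$. Here we set $\lambda=1$.
\end{itemize}
In both cases
\beq\label{mass}
\int\lambda^2\,|d\mu|\lesssim\gamma .
\eeq
All legs in $A_0$ are creating, while every vertex of $A-A_0$ has an annihilating
leg.

We shall repeatedly {\it reorder} a product
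$(F_1\cdots F_n)^*(x)\,F_1'\cdots F_n'(y)$ by anticommuting the primed legs to the
left. The result is a signed sum, over sets of contractions
$\{F_i^*(x),F_j'(y)\}$, of terms
\beq\label{reorder}
K(x-y)\,F'_{\rm rest}(y)\,F_{\rm rest}(x)^* .
\eeq
Here $K$ is the product of the contractions. Its Fourier transform is a
convolution of products of two multipliers, and we bound $\|\widehat K\|_\infty$
by Young's inequality. A contraction between vertices with parameters
$\lambda,\lambda'$ has a multiplier bounded by $1$. Its $L^1$ norm is
$\lesssim\lambda\lambda'$, unless it joins an exceptional leg to an outgoing leg
of a UV vertex. If two contractions of the latter type occur, both have $L^2$
norm $\lesssim1$. Finally, for vector-valued functions $u,u'$, Plancherel's
theorem gives
\beq\label{planch}
\Big|\iint K(x-y)\langle u'(y)|u(x)\rangle\,dx\,dy\Big|
\leq\|\widehat K\|_\infty\|u\|_{L^2}\|u'\|_{L^2}.
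\eeq

For a vector $\Theta$ in Fock space let
\[
M_j(\Theta)=\max_{0\leq i\leq j}\ \sup\|\psi(x_1)\cdots\psi(x_i)\Theta\|,
\]
the supremum being over positions and spins. For a low leg $F$ we have
$M_j(F\Theta)\lesssim\|F\|M_j(\Theta)$. For admissible $\Psi$ we have
$M_1(\Psi)\leq C$, and $\|F\Psi\|\leq\nu^{1/2}$ for every annihilating leg. Since
$\psi$ is an annihilating leg plus a bounded operator,
\beq\label{MF}
M_1(F\Psi)\lesssim\nu^{1/2}\qquad\mbox{if $F$ is low and annihilating.}
\eeq

\begin{lem}\label{ops}
(i) If $F$ is a low leg, then $\|[F,A]\Theta\|\lesssim\gamma\|F\|M_1(\Theta)$. The
same holds with $A_0$ or $A_\UV$ in place of $A$.

(ii) If $F,F'$ are low annihilating legs, then $S=\{F,[F',A_0]\}$ satisfies
$\|S\Theta\|\lesssim\gamma M_1(\Theta)$. For two such operators and admissible
$\Psi$,
\[
\langle S\Psi|S'\Psi\rangle=\langle S\Omega|S'\Omega\rangle+O(\gamma^2\nu).
\]
\end{lem}

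\begin{proof}
(i) The commutator is a superposition of operators $\cY=\int u(x)F_1F_2F_3(x)\,dx$
with $\|u\|_2\leq\|F\|$. Reorder $\cY^*\cY$. The term without contractions is
$-\cY\cY^*\leq0$. A term with $j\geq1$ contractions has
$\|\widehat K\|_\infty\lesssim\lambda^{2j-2}$. Also
$\|F_{\rm rest}^*\Theta\|\lesssim\lambda^{3-j}M_1(\Theta)$, because the adjoint of
an exceptional leg can be moved next to $\Theta$. By (\ref{planch}),
$\|\cY\Theta\|\lesssim\lambda^2\|F\|M_1(\Theta)$. Now use (\ref{mass}).

(ii) The operator $S$ is a superposition of operators $\cY=\int u\,F_1F_2\,dx$
with creating legs. Here $u$ is the product of two functions with low momenta and
$L^2$ norms $\lesssim\lambda$, so $\|u\|_1+\|u\|_2\lesssim\lambda^2$. Reorder
$\cY^*\cY'$. The fully contracted term is the expectation in $\Omega$ and is
$O(\lambda^2\lambda'^2)$. For the terms with one contraction use (\ref{planch}).
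For the term with none use $\|u\|_1$ and $\|u'\|_1$, and bound one
non-exceptional leg on each side by its norm. In either case one annihilating leg
acts on the state on each side. These terms are thus
$O(\lambda^2\lambda'^2M_1(\Theta)^2)$ in general, and $O(\lambda^2\lambda'^2\nu)$
for $\Theta=\Psi$.
\end{proof}

\section{Upper Bound to the Ground State Energy}\label{upsect}

\subsection{The trial state}

For regular $v$, let $\Psi$ be the normalized multiple of
\beq\label{trial}
e^{-A_\UV}e^{-A_\IR}\Omega .
\eeq
Both exponents are nilpotent, so this vector is not zero. It is a finite sum of
products of plane waves and continuous $H^1$ pair functions, and it is
admissible.

\begin{lem}\label{triallem}
This state satisfies $M_3(\Psi)\lesssim1$ and $\cE\lesssim\gamma^4$. Moreover
\beq\label{pair}
\big\|\cP[e^{il\cdot x}-\Pin b_l(x)]\Psi\big\|\leq C\gamma\Lambda^{-1/2}
\qquad\mbox{for }|x|\leq R .
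\eeq
\end{lem}

\begin{proof}
The operator $c_p+[c_p,A_\IR]=e^{-A_\IR}c_pe^{A_\IR}$ annihilates
$e^{-A_\IR}\Omega$. Write $F^\sharp=e^{-A_\UV}Fe^{A_\UV}$. Since $A_\UV$ is built
from mutually anticommuting operators, $F^\sharp=F+[F,A_\UV]$ for every leg.
Therefore
\beq\label{exact}
(c_p+T_p)\Psi=\big([c_p,A_\IR]-[c_p,A_\IR]^\sharp\big)\Psi,
\eeq
and the right side vanishes for $|p|>9\Lambda$.

Let $\psi^>=(1-\xi(\cdot/20))\psi$. Then $\|\psi-\psi^>\|\lesssim1$, and
$\psi^>\Psi=-[\psi^>,A_\UV]\Psi$ by (\ref{exact}). We have the operator bounds
\beq\label{opb}
\|[\psi(x),A_\UV]\|\lesssim\gamma,\qquad\|\{\psi(y),[\psi(x),A_\UV]\}\|\lesssim1,
\eeq
and the same with $\psi^>$. For the first, let the removed leg be the exceptional
one. The second is Lemma~\ref{short}. In $\psi^>(x_1)\cdots\psi^>(x_n)\Psi$,
replace the last factor by $-[\psi^>,A_\UV]$ and anticommute it to the left. The
anticommutators that arise commute with $\psi^>$. Hence
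$M_n(\Psi)\lesssim M_{n-1}(\Psi)$ for $n\leq3$, and $M_3(\Psi)\lesssim1$.

For a low leg $F$, the Jacobi identity and (\ref{opb}) give
$\|\{\psi(x),[F,A_\UV]\}\|\lesssim\gamma\|F\|$. Together with Lemma~\ref{ops}(i),
this shows that
\[
M_j([F,A_\UV]\Theta)\lesssim\gamma\|F\|M_{j+1}(\Theta),\qquad j=0,1.
\]
Only the two outgoing legs of an IR vertex are changed by $\sharp$. So any three
of its legs satisfy
$\|(F_1^\sharp F_2^\sharp F_3^\sharp-F_1F_2F_3)\Psi\|\lesssim\gamma\lambda^3$.
Plancherel's theorem, (\ref{exact}) and (\ref{mass}) give $\cE\lesssim\gamma^4$.
By (\ref{nub}) we then have $\nu\lesssim\gamma^2$ and
$\|(1-\xi)\psi\Psi\|\leq C\gamma\Lambda^{-1/2}$.

Now consider $\cP[(1-\Pin)e^{il\cdot x}]\Psi$. At least one of the two momenta
lies outside its Fermi ball. If the other lies inside, we have an operator of
norm at most $1$ times $(1-\xi)\psi$, which contributes at most
$C\gamma\Lambda^{-1/2}$. The rest is a sum of a bounded number of products $FF'$
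of annihilating legs. Each leg is low or equal to $\psi^>$, and we order them so
that $F$ is low if $F'$ is. In the identity
\beq\label{basic}
FF'+\{F,[F',A]\}=F\big(F'+[F',A]\big)+[F',A]F
\eeq
both terms on the right are $O(\gamma^2)$ when applied to $\Psi$. For low $F'$
this follows from (\ref{exact}), the bound just proved for its right side,
Lemma~\ref{ops}(i) and (\ref{MF}). For $F'=\psi^>$ the first term vanishes and
the second is bounded by (\ref{opb}). The anticommutators add up to
$\cP[\int_k(1-\Pout)\omega e^{ik\cdot x}]$. The left side of (\ref{pair}) is
therefore at most $\|\cP[\phi_x]\Psi\|+C\gamma\Lambda^{-1/2}$. By
Lemma~\ref{short}, $\|\cP[P\phi_x]\|\leq C\gamma/\Lambda$. Each term of
$\cP[(1-P)\phi_x]$ has an annihilating leg, so this part contributes
$O(\gamma\nu^{1/2})=O(\gamma^2)$.
\end{proof}

\subsection{Deleting particles}

Let $v$ now be any potential allowed in Theorem~\ref{T1}. Put $R=2R_0$ and
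$\eta=\Lambda^{-1/2}$. The set $\{\varphi_0<\eta\}$ is a ball of radius
$r_*\leq R$. Define
\beq\label{defU}
f=\min\{1,\varphi_0/\eta\},\qquad
U=v\,1_{|x|>r_*}+\frac{2\varphi_0'(r_*)}\eta\,\delta_{|x|=r_*},
\eeq
where $\delta_{|x|=r_*}$ is surface measure. (If the ball is empty, $f=1$ and
$U=v$.) The zero-energy solution for $U$ is $\max\{\varphi_0,\eta\}$. So $U$ is
regular, it has the same scattering length as $v$, and $\int U\leq\gamma/\eta$.
The equation for $\varphi_0$ gives, for bounded $u\in H^1$,
\beq\label{weak}
\int\big[\nabla f\cdot\nabla(fu)+\tfrac12vf^2u\big]=\tfrac12\int Uu .
\eeq
Let $H_U$ be the Hamiltonian on the torus with the potential $U$.

\begin{lem}\label{thin}
Let $\Psi$ be continuous and admissible for $H_U$, with two- and three-particle
densities $\rho^{(2)}$ and $\rho^{(3)}$. Then, as $L\to\infty$,
\[
e\leq L^{-d}\langle\Psi|H_U|\Psi\rangle+CR^d\sup_{|x-y|<r_*}\rho^{(2)}(x,y)
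+CR^{2d-2}\sup\rho^{(3)}+o(1).
\]
\end{lem}

\begin{proof}
Write $f_{ij}=f(x_i-x_j)$, and similarly $v_{ij}$ and $U_{ij}$, with distances on
the torus. Let $f_i=\prod_{j\neq i}f_{ij}$. We use
\[
|\nabla_i(f_i\Psi)|^2=f_i^2|\nabla_i\Psi|^2+\nabla_if_i\cdot\nabla_i(f_i|\Psi|^2),
\]
apply (\ref{weak}) with $u=|\Psi|^2\prod_{j'\neq i,j}f_{ij'}^2$, and bound $f$ by
$1$. Since $\int|\nabla f|\leq CR^{d-1}$, the result is
\beq\label{jas}
\sum_i\int\Big[|\nabla_i(f_i\Psi)|^2+\tfrac12\sum_{j\neq i}v_{ij}f_i^2|\Psi|^2\Big]
\leq\langle\Psi|H_U|\Psi\rangle+CL^dR^{2d-2}\sup\rho^{(3)} .
\eeq

Let $0\leq\vartheta\leq1$ vanish near the boundary of the cube and equal $1$ at
distance more than $1$ from it, with $|\Delta\vartheta|\leq C$. Given the
positions, mark each pair with probability $1-f_{ij}^2$ and each particle with
probability $1-\vartheta(x_i)^2$, all independently. Let
$w_{\mathfrak m}(x_1,\dots,x_N)$ be the probability of the marking
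${\mathfrak m}$. A particle {\it survives} if neither it nor any pair containing
it is marked.

Fix ${\mathfrak m}$ and the positions of the particles that do not survive. As a
function of the survivors, $w_{\mathfrak m}^{1/2}\Psi$ has the required
antisymmetry and vanishes on the boundary. It is thus a trial function for
$E_0(\{N_\sigma^{\mathfrak m}\},L)$, where $N_\sigma^{\mathfrak m}$ counts the
survivors. If $i$ survives, then
$w_{\mathfrak m}=\vartheta(x_i)^2f_i^2w'_{\mathfrak m}$. The factor
$w'_{\mathfrak m}$ does not depend on $x_i$, and its sum over all markings in
which $i$ survives is $1$. Assign half of each pair energy to each partner, sum
over ${\mathfrak m}$, and use $v\geq0$. This gives
\[
\sum_{\mathfrak m}\|w_{\mathfrak m}^{1/2}\Psi\|^2E_0(\{N_\sigma^{\mathfrak m}\},L)
\leq\sum_i\int\Big[|\nabla_i(\vartheta(x_i)f_i\Psi)|^2
+\tfrac12\sum_{j\neq i}v_{ij}f_i^2|\Psi|^2\Big].
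\]
Removing $\vartheta$ costs at most $CL^{d-1}$, because
$\int|\nabla(\vartheta u)|^2=\int(\vartheta^2|\nabla u|^2-\vartheta\Delta\vartheta\,|u|^2)$
and $\Psi$ has constant density.

The coefficients on the left sum to $1$. By (\ref{sub}) and convexity, the left
side is at least $(L+R_0)^de(\bar\rho)$, where $(L+R_0)^d\bar\rho_\sigma$ is the
mean of $N_\sigma^{\mathfrak m}$. The mean number of deleted particles is at most
\[
\iint\big(1-f(x-y)^2\big)\rho^{(2)}(x,y)\,dx\,dy+CL^{d-1}.
\]
Finally, $0\leq e\leq C$ on $[0,2]^q$, as one sees by giving each particle its own
box. By convexity, restoring the deleted density raises $e$ by at most $C$ times
that density. Now insert (\ref{jas}).
\end{proof}

We apply Lemma~\ref{thin} to the state (\ref{trial}) built from $U$. By
Lemma~\ref{triallem}, $\rho^{(3)}\lesssim1$ and
$\cS\leq C\gamma^2\Lambda^{-1}\int U\leq C\gamma^3\eta$. So (\ref{key}) gives
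\[
L^{-d}\langle\Psi|H_U|\Psi\rangle\leq e_*(U)+C\gamma^3\eta .
\]
For $|x|<r_*$ the function $b_l$ belonging to $U$ equals $\eta\gL/\gamma+O(R)$.
Also $\|\cP[\Pin]\Psi\|\leq1+O(\nu^{1/2})$. Hence (\ref{pair}) implies that
$\rho^{(2)}\leq C\eta^2$ at distances below $r_*$, and we conclude that
$e\leq e_*(U)+C\gamma^3\eta$.

It remains to compare $e_*(U)$ with $e_*(v)$. By (\ref{re}), $r_e(U)\leq r_e(v)$.
In the second problem in (\ref{scat}) for $U$, use the trial function that equals
$\varphi_1$ for $|x|\geq r_*$ and is constant inside. The first bound of
Lemma~\ref{two} extends to $v$ by monotone approximation, so
$r_*\varphi_1(r_*)\leq4R\eta$. This gives
\[
a_p(U)^3\leq a_p(v)^3+C(\gamma/\eta)(R\eta)^2 .
\]
Thus $e\leq e_*(v)+C\gamma^3\eta$. As $\eta=\gamma^\kappa$, this is the upper
bound in Theorem~\ref{T1}.

\section{Lower Bound to the Ground State Energy}\label{lowsect}

We now prove Proposition~\ref{main}, using only Section~\ref{sqsect}. Until the
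last paragraph $v$ is regular and $\Psi$ is any admissible state. We abbreviate
$\langle\Psi|\cdot|\Psi\rangle$ by $\langle\,\cdot\,\rangle$.

\subsection{The square of the cubic correction}

Let $\epsilon_2=\epsilon(p)+\epsilon(p')$ be the energy of the outgoing pair, and
define the two-body kernel
\[
Z=\omega^*\epsilon_2\,\omega-\omega_\IR^*\epsilon_2\,\omega_\IR .
\]
Kernels are composed by integrating over the intermediate relative momentum.

\begin{lem}\label{square}
Up to errors $O(\gamma^2\nu L^d)$, each of the following operators has the same
expectation in $\Psi$ as in $\Omega$:
\[
\mbox{(i) }\sum_p\big|[c_p,A-A_0]\big|^2,\qquad
\mbox{(ii) }\sum_pu(p)\big|[c_p,A_0]\big|^2,\qquad
\mbox{(iii) }\sum_p\epsilon(p)|T_p|^2-\dG(Z).
\]
Here $|T|^2=T^*T$ and $0\leq u\leq1$. The expectation of (i) in $\Omega$ is zero.
\end{lem}

\begin{proof}
Put $u=1$ in (i) and $u=\epsilon$ in (iii). Each sum, divided by $L^d$, is a
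superposition over two vertices of
\[
L^{-d}\iint K_0(x-y)\,(F_1F_2F_3)^*(x)\,F_1'F_2'F_3'(y)\,dx\,dy .
\]
One creating leg has been removed from each vertex, and $\widehat K_0$ is $u$
times the multipliers of the removed legs. These legs are both outgoing or both
hole legs. When an outgoing leg of a UV vertex is removed, we let it carry $w$.
Then $\|\widehat K_0\|_\infty\lesssim1$. Also $\|\widehat K_0\|_1\lesssim1$, except
in one case: $u=\epsilon$, both vertices are UV, and the removed legs are
outgoing.

Reorder, and consider a term (\ref{reorder}) in which each vertex keeps an
uncontracted creating leg. Select one such leg on each side, the exceptional one
if it is uncontracted. In (\ref{planch}) the selected legs give $\nu^{1/2}$ each.
Each of the other four legs gives $\lambda$ or $\lambda'$, through its norm or
through the $L^1$ norm of its contraction. If there are contractions not
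controlled in $L^1$, we use their $L^\infty$ or $L^2$ norms together with
$\|\widehat K_0\|_1$. The term is therefore $O(\lambda^2\lambda'^2\nu)$, unless we
are in the excepted case and the two exceptional legs are contracted. It vanishes
in $\Omega$.

Outgoing legs contract only with outgoing legs. So we have covered all terms in
which some outgoing leg is uncontracted. In the other terms we contract the
outgoing legs and leave the incoming ones in their original order.

If hole legs were removed, what is left is $K(x-y)F^*(x)F'(y)$ with
$\|\widehat K\|_\infty\lesssim\lambda^2\lambda'^2$. By (\ref{cc}), its expectations
in $\Psi$ and $\Omega$ differ by $O(\lambda^2\lambda'^2\nu)$ per unit volume.

If outgoing legs were removed, two incoming legs are left on each side. In (i)
each pair contains an annihilating leg, and (\ref{planch}) gives $O(\nu)$
directly. In (iii) these terms sum to $\dG(Z)$ plus the contribution of two IR
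vertices. In that contribution, and in (ii), all legs are creating and the
excepted case does not occur. Reordering then leaves a constant and terms
estimated above. The lemma follows from (\ref{mass}).
\end{proof}

\subsection{A priori bounds}

The expectation of (ii) in $\Omega$ is at most
$CL^d\sum_{\sigma,\tau}\int_{h,h',k}|\omega P|^2\big(u(p)+u(h)\big)$. For $u=1$
this is $O(\gamma^2L^d)$, by (\ref{mass}). For $u=(1-\xi)^2$ it is at most
$C\gamma^2L^d/\Lambda$. Write $c_p=(c_p+T_p)-T_p$. Since $\epsilon\geq1$ on the
support of $1-\xi$, Lemma~\ref{square} gives
\[
\|(1-\xi)\psi\Psi\|^2\leq C\cE+C\gamma^2/\Lambda+O(\gamma^2\nu).
\]
In the same way, using (\ref{shell}) for the modes with $\epsilon\leq\zeta$ and the
trivial bound $\nu\leq C$, we get
$\nu\lesssim\zeta+\cE/\zeta+\gamma^2\lesssim\zeta$. This proves (\ref{nub}). Below
we use $\gamma\leq\zeta^{1/2}$ without comment.

\begin{lem}\label{apriori}
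Let $F_1,\dots,F_4$ be low annihilating legs and $S=\{F_3,[F_4,A_0]\}$. Then
\beq\label{twoleg}
\|(F_3F_4+S)\Psi\|\lesssim\zeta,
\eeq
and
\begin{align}
\langle F_1^*F_2^*F_3F_4\rangle&=\langle A_0\Omega|F_1^*F_2^*F_3F_4|A_0\Omega\rangle
+O(\gamma\zeta+\zeta^2),\label{e22}\\
\langle F_1^*F_2F_3F_4\rangle&=O(\zeta^{3/2}),\label{e13}\\
\langle F_1F_2F_3F_4\rangle&=-\langle\Omega|F_1F_2F_3F_4A_0|\Omega\rangle+O(\zeta).\label{e04}
\end{align}
\end{lem}

\begin{proof}
Split $F_3$ and $F_4$ into dyadic shells $2^j\leq\epsilon<2^{j+1}$. The number of
shells is $\lesssim1$. Both $F_3F_4$ and $S$ are bilinear and antisymmetric in
the two legs. It thus suffices to treat legs $F,F'$ in shells $j\leq j'$. We use
(\ref{basic}) with $A_0$ in place of $A$. By (\ref{shell}), the definition of
$\cE$ and Lemma~\ref{square}(i),
\[
\|F\|\lesssim2^{j/2},\qquad
\|(F'+[F',A_0])\Psi\|\leq2^{-j'/2}\cE^{1/2}+O(\gamma\nu^{1/2})\lesssim2^{-j'/2}\zeta .
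\]
The product of these is $O(\zeta)$. By Lemma~\ref{ops}(i) and (\ref{MF}), also
$\|[F',A_0]F\Psi\|\lesssim\gamma\nu^{1/2}\lesssim\zeta$. This proves
(\ref{twoleg}).

Since $S\Omega=F_3F_4A_0\Omega$, Eq.~(\ref{e22}) follows from (\ref{twoleg}) and
Lemma~\ref{ops}(ii). In (\ref{e13}), replacing $F_3F_4$ by $-S$ costs
$O(\nu^{1/2}\zeta)$. Next, $F_2S=SF_2+[F_2,S]$, and
$\langle F_1^*SF_2\rangle=O(\gamma\nu)$. The commutator $[F_2,S]$ is linear in
the $c_p^*$, so $\langle F_1^*[F_2,S]\rangle=0$ by (\ref{cc}). In (\ref{e04}) the
same replacement costs $O(\zeta)$, and
\[
F_1F_2S=\langle\Omega|F_1F_2S|\Omega\rangle+SF_1F_2+[F_1,S]F_2-[F_2,S]F_1 .
\]
As $\|[F_i,S]\|=\|F_iS\Omega\|\lesssim\gamma$, the last three terms have
expectation $O(\gamma\nu^{1/2})$.
\end{proof}

\subsection{Putting it together}

Let $B(k,l)=\int v\,\overline{b_k}\,b_l$. Expanding $\cS$ shows that the
interaction energy is $L^d\cS+\langle\dG(W)\rangle$, where
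\[
W=G\Pin+(G\Pin)^*-\Pout B\,\Pin .
\]
Since the particle numbers are fixed, the kinetic energy is
$E_{\rm F}+\sum\epsilon\|c_p\Psi\|^2-\delta\nu L^d$, where $E_{\rm F}$ is that of
$\Omega$. Our choice of $D$ makes $\sum\epsilon\,c_p^*T_p=\dG(D\omega)$. We expand
$\cE$ and use Lemma~\ref{square}(iii) to obtain
\begin{align}
\langle H\rangle={}&E_{\rm F}+\langle\Omega|\dG(W)|\Omega\rangle
-\sum_p\epsilon\|c_pA_0\Omega\|^2+L^d(\cE+\cS)\nonumber\\
&+\langle\dG(V)\rangle-\langle\Omega|\dG(V)|\Omega\rangle+O(\gamma^2\nu L^d).\label{ident}
\end{align}
Here
\[
V=W-D\omega-(D\omega)^*-Z
=\theta G(\Pin-QP)+\big(\theta G(\Pin-QP)\big)^*-\Pout B\,\Pin-Z .
\]
All four momenta in $V$ are low. Put $\dG(V)$ in normal order with respect to the
$c_p$, and let $V_{22}$ be the part with two creating and two annihilating legs.
Define the number $e_\Lambda$ by
\beq\label{eL}
L^de_\Lambda=E_{\rm F}+\langle\Omega|\dG(W)|\Omega\rangle-\sum_p\epsilon\|c_pA_0\Omega\|^2
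+\langle A_0\Omega|V_{22}|A_0\Omega\rangle-2\,{\rm Re}\,\langle A_0\Omega|\dG(V)|\Omega\rangle .
\eeq
The next lemma concerns explicit integrals only. It is proved in the appendix.

\begin{lem}\label{const}
Let $V_1=\theta(\Pin-QP)+\big(\theta(\Pin-QP)\big)^*-\Pout\Pin$. Then $V-\gL V_1$
has size $\lesssim\gamma^2$. Moreover $|e_\Lambda-e_*(v)|\leq C\gamma^3/\Lambda$.
\end{lem}

Consider first the quadratic part of the normal ordered $\dG(V)$. The kernel
$V-\gL V_1$ contributes $O(\gamma^2\nu)$ per unit volume. For equal spins $V_1$ is
symmetric in $p,p'$ and does not contribute. For unequal spins and
$|h'|\leq k_\tau$, its diagonal is $1-(1-\xi(h))^2$. The constant $1$ drops out
because the particle numbers are fixed. By (\ref{nub}), the rest contributes at
most $C\gamma^3/\Lambda+O(\gamma\zeta^2)$ in modulus.

The quartic part is a superposition of products of four low legs, with
coefficients of total modulus $\lesssim\gamma$. We have $QV_1P=0$, so for the
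terms with four creating or four annihilating legs the total is
$\lesssim\gamma^2$. Inserting (\ref{e22})--(\ref{e04}) into (\ref{ident}) gives
\[
\big|L^{-d}\langle H\rangle-e_\Lambda-\cE-\cS\big|
\leq C\gamma^3/\Lambda+O\big(\gamma\zeta^2+\gamma\zeta^{3/2}\big).
\]
By the choice of $\kappa$ and Young's inequality, the last term is at most
$\frac12\zeta^2+C\gamma^{18/5}$. With Lemma~\ref{const}, this proves
Proposition~\ref{main}.

Now let $v$ be general and $v_n=\min\{v,n\}$. A Dirichlet wave function in a cube
of side $L-R_0$ is a trial function on the torus of side $L$. On the torus the
ground state for $v_n$ can be chosen admissible. Since $\cE,\cS\geq0$, we get
$e\geq e_*(v_n)-C\gamma^3/\Lambda$, uniformly for large $n$. By monotone
convergence in (\ref{scat}), the scattering lengths and the minimizers for $v_n$
converge to those for $v$. Hence $e_*(v_n)\to e_*(v)$, and Theorem~\ref{T1} is
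proved.

\section{The Two-Dimensional Gas}\label{2dsect}

The many-body estimates used the dimension only through (\ref{shell}) and the
bound $\int_{|k|>s}|k|^{-4}\leq C/s$ for $s\geq1$. Both hold in 2D. We list the
changes in the two-body input, again with $\kf=1$.

Take $R=\gamma^2$. This exceeds $R_0$ at low density, since $a$ is exponentially
small in $1/\gamma$. Normalize $\varphi_0$ to equal $(\gamma/4\pi)\ln(|x|/a)$
outside the range of $v$, so that $\int v\varphi_0=\gamma$ for regular $v$. Set
$\varphi_1=0$, $a_p=0$ and $E_{\rm sr}=0$. In (\ref{run}) define
\[
\frac1{\gL}=\frac1\gamma-\int_k\frac{\xi(k)^2-1_{|k|\leq1}}{2k^2}.
\]
The bounds (\ref{Gb}) are immediate. The inverse Fourier transform of $\cG$ decays
rapidly. It equals $(4\pi)^{-1}\ln(2e^{-C_{\rm E}}/|x|)$ plus a smooth radial
function whose value at $0$ is $1/\gL-1/\gamma$. The convolution of the
logarithmic part with $g$ is $\gL/\gamma-b_l$, because the difference is harmonic
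and vanishes for $|x|>R$. Since $0\leq\varphi_0\leq C$ for $|x|\leq1$, it follows
that $\Phi_l=O(1)$. It also follows that
\[
\Phi_l(x)=1-b_l(x)+O(\gamma R^2)\qquad\mbox{for }|x|\leq R .
\]
This replaces (\ref{Phi}). Lemma~\ref{short} remains true because now
$e^{il\cdot x}=1+O(\gamma^2)$ for $|x|\leq R$.

In the appendix, (\ref{A1}) holds with $a_p=0$. In (\ref{A2}) we have
$G(\pm l,l)=\gL+O(\gamma^5)$. The integral there equals $\gL^2z+O(\gamma^2R)$, by
$|\widehat g^2-\gL^2|\leq C\gamma^2R|k|$ and the $|k|^{-4}$ decay of $Q/D-\cG$.
Hence $\cT=\gL-\gL^2z+O(\gamma^4)$. The relation $z=I^\delta+1/\gamma-1/\gL$ holds
with the 2D definitions, and the rest of the appendix is unchanged. This proves
Proposition~\ref{main} and the lower bound.

For the upper bound use (\ref{defU}) with $\eta=\varphi_0(R)\geq\frac12$ and
$r_*=R$. Then $U$ has the scattering length of $v$, and $\int U\leq2\gamma$. So
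$\cS\leq C\gamma^3/\Lambda$ for the trial state. The two error terms in
Lemma~\ref{thin} are $O(R^2)=O(\gamma^4)$, since $M_3(\Psi)\lesssim1$. This
completes the proof of Theorem~\ref{T2}.

\appendix
\section{Proof of Lemma~\ref{const}}

{\it The integrals.} Let $t^\delta=QP/(2k^2-2l^2+4\delta)$, and define
$I^\delta,J^\delta,X^\delta,Y^\delta$ with $t^\delta$ in place of $t$. For
$|k|\geq3$ we have $t\leq Ck^{-2}$, $|t-P/(2k^2)|\leq Ck^{-4}$ and
$|t-t^\delta|\leq C\delta k^{-4}$. For $|k|\leq3$ write $t$ as an integral over
$s>0$ of a product of four factors of the form $e^{-s|p^2-k_\sigma^2|}$. Each
factor has $L^2$ norm at most $C(1+s)^{-1/2}$ on the relevant ball. Apply
Schwarz's inequality in the integrated momentum. The contribution to the $L^2$
norm of each of $I,J,X,Y$ is then at most $C\int(1+s)^{-2}ds<\infty$. Passing to
$t^\delta$ changes these functions in $L^2$ by at most
$C\int\min\{1,\delta s\}(1+s)^{-2}ds\lesssim\gamma^4$. We may therefore use
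$t^\delta$ in $E_2$ and $E_3$.

On the support of $P$ define
\[
y=\int_k\frac{\Pout Q}D,\qquad y_\theta=\int_k\frac{\theta Q}D,\qquad
z=\int_k\Big(\frac QD-\cG\Big)=I^\delta+\frac1\gamma-\frac1{\gL}.
\]
All three are $O(1)$, since $\int\lambda^2ds\lesssim1$. By (\ref{den}),
$|z-y|\leq C/\Lambda$.

\medskip
{\it The kernel $V$.} Integrating (\ref{Phi}) against $v\overline{b_k}$ gives, for
$|k|,|l|\lesssim1$,
\beq\label{A1}
\int_{k'}\cG(k')G(k',k)G(k',l)=\gL+8\pi a_p^3\,k\cdot l-B(k,l)+O(\gamma^4).
\eeq
Both sides are affine in $k$ and in $l$. The kernel $Z$ is $\Pout\Pin$ times the
same integral, with $\cG$ replaced by a function supported in $|k'|\geq4\Lambda$.
As in (\ref{den}), this function differs from $\cG$ by $O((1+|k'|)^{-4})$,
together with its derivatives in the external momenta. So
$\Pout B\,\Pin+Z-\gL\Pout\Pin$ has size $\lesssim\gamma^2$. On low momenta
$G-\gL$ has size $\lesssim\gamma^3$. This proves the first claim.

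We need one block of $V$ more precisely. When both incoming momenta of $\omega$
lie outside the Fermi balls, $D=\epsilon_2$. Hence
$QZP=QP\,\Pout\int_{k'}\chi G(k',k)G(k',l)/D$. By (\ref{A1}) and (\ref{Gb}),
\beq\label{QVP}
QVP=QP\,\Pout\big[\gL^2(y_\theta-z)+O(\gamma^{5/2})\big].
\eeq

\medskip
{\it The terms of (\ref{eL}) without $V$.} The first term gives the energy of the
ideal gas. The next two, divided by $L^d$, equal
\[
\frac12\sum_{\sigma,\tau}\int_{h,h'}P\,\big[\cT(l,l)-\delta_{\sigma\tau}\cT(-l,l)\big],
\]
where
$\cT(l',l)=G(l',l)+G(l,l')-B(l',l)-\int_kQ\,G(k,l')G(k,l)/D$. By (\ref{A1}),
\beq\label{A2}
\cT(l',l)=G(l',l)+G(l,l')-\gL-8\pi a_p^3\,l\cdot l'
-\int_k\Big(\frac QD-\cG\Big)G(k,l')G(k,l)+O(\gamma^4).
\eeq
For $l'=\pm l$, Taylor's formula gives
$G(l',l)=\gL-\frac16l^2\int g|x|^2+8\pi a_p^3\,l\cdot l'+O(\gamma^5)$. On
$|k|\leq\Lambda$ the function $Q/D-\cG$ has $L^1$ norm $O(1)$. On $|k|>\Lambda$ it
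is even and equals $l^2/(2k^4)+O(k^{-6}+\delta k^{-4})$. By (\ref{Gb}) and the
oddness of $G_1$, the integral in (\ref{A2}) is therefore
\[
\gL^2z+l^2\int_k\frac{\widehat g^2-\gL^2}{2k^4}+O(\gamma^4).
\]

The function $u=1-\varphi_0-a/|x|$ has compact support, and
$\widehat u=(\gamma/\gL)(\widehat g-\gL)/(2k^2)$. The integrand in (\ref{re}) is
$2u-u(u+2a/|x|)$. So Plancherel's theorem gives
\[
\frac{\gL^2}{\gamma^2}\,4\pi a^2r_e
=-\frac{\gL}{3\gamma}\int g|x|^2-\int_k\frac{\widehat g^2-\gL^2}{2k^4}.
\]
Since $\gL/\gamma=1+O(\gamma)$, we arrive at
\beq\label{A3}
\cT(l',l)=\gL-\gL^2z+4\pi a^2r_e\,l^2+8\pi a_p^3\,l\cdot l'+O(\gamma^4).
\eeq
For equal spins only the $p$-wave term survives in $\cT(l,l)-\cT(-l,l)$. The mean
of $l^2$ over the two Fermi balls is $\frac3{20}(k_\sigma^2+k_\tau^2)$. The terms
with $r_e$ and $a_p$ thus add up to $E_{\rm sr}$.

\medskip
{\it The terms of (\ref{eL}) with $V$.} By (\ref{Gb}),
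$|G-\gL|\leq C\gamma\min\{1,R|k|\}$ on the support of $P$. For low annihilating
legs, replacing $\omega P$ by $\gL t^\delta$ therefore changes the vector
$FF'A_0\Omega$ by $O(\gamma R^{1/2})$ in norm. We make this replacement, use
$\gL V_1$ in $V_{22}$, and insert (\ref{QVP}). The total error is
$O(\gamma^{7/2})$. Equal spins then drop out, as their kernels are symmetric in
$p,p'$.

For fixed $\sigma<\tau$ and $(h,h')$, the last term of (\ref{eL}) gives
$-2\gL^3(y_\theta-z)y$. The part of $V_{22}$ that acts on two particles gives
$\gL^3(2y_\theta y-y^2)$. Adding the first two terms of (\ref{A3}), we obtain
\[
\gL-\gL^2z+\gL^3z^2-\gL^3(z-y)^2 .
\]
The last term is at most $C\gamma^3/\Lambda^2$ in modulus. Because
$1/\gL+z=1/\gamma+I^\delta$, the others equal
$\gamma-\gamma^2I^\delta+\gamma^3(I^\delta)^2+O(\gamma^4)$. This yields the first
order term, $\gamma^2E_2$, and the $I^2$ term of $\gamma^3E_3$.

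In the remaining parts of $V_{22}$ we have $|V_1|\leq2$, and $V_1=1$ unless a
particle momentum exceeds $\Lambda/2$. In that event momentum conservation makes
all particle momenta comparable, and both factors $t^\delta$ are at most
$Ck^{-2}$. So replacing $V_1$ by $1$ costs at most
$C\gamma^3\int_{|k|>\Lambda/4}|k|^{-4}\leq C\gamma^3/\Lambda$. Write
$\psi_\sigma=\alpha_\sigma+\beta_\sigma^*$, where $\alpha_\sigma$ annihilates
particles and $\beta_\sigma$ annihilates holes. These parts of $V_{22}$ become
\[
\gL\int\Big[\sum_{\sigma<\tau}|\beta_\sigma\beta_\tau|^2
-\sum_{\sigma\neq\tau}|\beta_\tau\alpha_\sigma|^2
+\sum_{\sigma\neq\tau}(\beta_\sigma\alpha_\sigma)^*\beta_\tau\alpha_\tau\Big]dx,
\]
to be evaluated in the vector
$\gL L^{-d}\sum_{\sigma<\tau}\sum t^\delta_{\sigma\tau}
(a^*_{p\sigma}a_{h\sigma})(a^*_{p'\tau}a_{h'\tau})\Omega$.
Acting on this vector, $\beta_\sigma\beta_\tau$ leaves two particles with
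amplitude $\gL J^\delta_{\sigma\tau}$, up to sign. The operator
$\beta_\tau\alpha_\sigma$ leaves a $\tau$ particle and a $\sigma$ hole with
amplitude $\gL X^\delta_{\tau\sigma}$, again up to sign. At $x=0$, the operator
$\beta_\tau\alpha_\tau$ leaves
$\gL L^{-d}\sum_{\tau'\neq\tau}\sum Y^\delta_{\tau'\tau}\,a^*_{p\tau'}a_{h\tau'}\Omega$.
Taking inner products and using $\gL^3=\gamma^3+O(\gamma^4)$, we obtain the other
three terms of $\gamma^3E_3$. This proves the lemma.

\end{document}
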